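\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}\renewcommand{\P}{\mathbb P}
\newcommand{\LL}{\mathbb L}\newcommand{\X}{\mathcal X}\renewcommand{\O}{\mathcal O}
\newcommand{\F}{\mathscr F}\newcommand{\one}{\mathbf 1}\newcommand{\ii}{\mathrm i}
\newcommand{\orb}{\mathrm{orb}}\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\cor}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\fr}[1]{\langle #1\rangle}

\title[Descendant invariance under orbifold flops]{Descendant invariance under toric $K$-equivalences and simple orbifold flops}
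\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Chen, Chong and Lin showed that the toric flops with weights $(1^{2p+q};2^p,1^q)$ preserve quantum cohomology through a graded isometry, once analytic continuation is replaced by an isomorphism of differential fields. We prove such an invariance for {\it every toric $K$-equivalence} of projective toric orbifolds, and for simple flops of {\it arbitrary weights} between projective orbifolds which need not be toric. It holds in all genera and for {\it descendants}, with no symplectic transformation. Coordinates of age one, if there are any, are kept as variables.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation and our contribution}
Simple flops of projective manifolds preserve the quantum product and the ancestor potentials after analytic continuation \cite{LLW,ILLW}. For orbifolds, analytic continuation gives less. The crepant transformation theorems of \cite{CIJ,CI} compare the two theories by a symplectic transformation which depends on the loop variable $z$, and the Frobenius structures need not continue to each other \cite{CIT}. For descendants such a transformation appears even in the smooth case \cite{CT}.

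Chen, Chong and Lin proposed to allow an arbitrary isomorphism of differential fields, called a regularization map. They credit this idea jointly to S.-Y. Lee. Their result is the following.

\begin{thm}[\cite{CCL}]\label{ccl}
For the projective local model of the flop with weights $\vec a=(1^{2p+q})$, $\vec b=(2^p,1^q)$, a graded isometry of orbifold cohomology and a regularization map identify the big quantum products and the ancestor theories in all genera.
\end{thm}

Their proof computes the quantum products one by one, and other weights are left for future work. Comparisons through maps of explicit rings of functions were also known in other examples, such as \cite{ShZ,LP}.

We remove the restriction on the weights, pass from local models to global spaces, and include descendants. The main point is Theorem \ref{key}. The two orbifold gradings are, up to harmless factors, the Deligne splittings of two limits of a single variation of mixed Hodge structure. They are therefore conjugate under its algebraic monodromy group. The conjugating element supplies both the isometry and the regularization map.

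\subsection{Set-up}
An {\it orbifold} is a smooth proper Deligne--Mumford stack $\X$ with projective coarse space. Let $H(\X)$ be its complex Chen--Ruan cohomology; ``degree'' means half the real degree. Write $\tau=t+\tau'\in H(\X)$ with $t$ in the untwisted part $H^2(\X)$, and put $\tau\cdot d=t\cdot d$ for $d\in H_2(\X,\Q)$. The {\it correlators} are
\[
\cor{\alpha_1\psi^{k_1},\dots,\alpha_n\psi^{k_n}}_g(\tau)=\sum_{d,l}\frac1{l!}\langle\alpha_1\psi^{k_1},\dots,\alpha_n\psi^{k_n},\tau^{\otimes l}\rangle_{g,n+l,d},\qquad (g,n)\ne(1,0).
\]
By the divisor equation they are polynomials in $t$ and power series in $Q^d=e^{t\cdot d}$ and $\tau'$. The genus one potential enters through its derivatives. For a subspace $H^2(\X)\subset B\subset H^2_\orb(\X)$, let $L(\X,B)$ be the field generated over $\C$ by all correlators restricted to $\tau\in B$. It is closed under the derivations $\partial_\alpha$, $\alpha\in B$.

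\begin{definition}
A {\bf descendant correspondence} over $(B^+,B^-)$ consists of a graded isometry $\F:H(\X^+)\to H(\X^-)$ with $\F1=1$ and $\F B^+=B^-$, and a $\C$-linear field isomorphism $\phi:L(\X^+,B^+)\to L(\X^-,B^-)$, such that for all correlators
\[
\phi\cor{\alpha_1\psi^{k_1},\dots,\alpha_n\psi^{k_n}}_g^{\X^+}=\cor{\F\alpha_1\psi^{k_1},\dots,\F\alpha_n\psi^{k_n}}_g^{\X^-}.
\]
If $\X^\pm$ are isomorphic in codimension one, identify $H_2(\X^\pm,\Q)$ by duality with the proper transform of divisors. The correspondence {\bf preserves Novikov variables} if $\F\alpha\cdot d=\alpha\cdot d$ on $B^+$, and $\phi$ extends by $Q^d\mapsto Q^d$ to the fields with all $Q^d$ adjoined.
\end{definition}

Note that $\phi\partial_\alpha=\partial_{\F\alpha}\phi$. If $B^\pm=H^2(\X^\pm)$ and Novikov variables are preserved, then Taylor expansion in $\tau'$ shows that $(\phi,\F)$ is a quantum correspondence in the sense of \cite{CCL}.

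Let $\vec a,\vec b$ be sequences of at least two positive integers with $\sum a_i=\sum b_j$. The local model $\mathcal P^+\dashrightarrow\mathcal P^-$ consists of the quotients by $(\C^*)^2$ with characters $(a_ih,\,b_j(\xi-h),\,\xi)$, for the two chambers adjacent to the ray of $\xi$. Its exceptional loci are $\P(\vec a)$ and $\P(\vec b)$. A {\it simple flop with weights $(\vec a,\vec b)$} is a flop of orbifolds over a projective variety $X_0$ which is isomorphic to this model near its exceptional loci $Z^\pm$. Put
\[
S_o^+=\Big\{\kappa\in(0,1):\ \text{some }a_i\kappa\in\Z,\ \text{no }b_j\kappa\in\Z,\ \textstyle\sum_i\fr{-a_i\kappa}+\sum_j\fr{b_j\kappa}=1\Big\},
\]
where $\fr{\cdot}$ is the fractional part. Define $S_o^-$ by exchanging $\vec a$ and $\vec b$. These sets index the sectors of age one contained in $Z^\pm$. Let $\one^\pm_\kappa$ be their fundamental classes, and put
\[B_o^\pm=H^2(\X^\pm)\oplus\bigoplus\nolimits_{\kappa\in S_o^\pm}\C\one_\kappa^\pm .\]

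\subsection{Main results}
\begin{thm}[= Theorem \ref{Keq}]\label{mainA}
Let $\X^+\dashrightarrow\X^-$ be a toric $K$-equivalence of projective toric orbifolds with trivial generic stabilizers. There is a descendant correspondence over $B^\pm=H^2_\orb(\X^\pm)$. If the map is an isomorphism in codimension one, there is one which preserves Novikov variables.
\end{thm}

For $\Q$-factorial terminal toric varieties we have $H^2_\orb=H^2$ by the Reid--Tai criterion, and $K$-equivalences are isomorphisms in codimension one. So every toric $K$-equivalence between such projective varieties admits a quantum correspondence.

\begin{thm}[= Theorems \ref{wall} and \ref{global}]\label{mainB}
Let $\X^+\dashrightarrow\X^-$ be a toric flop, or a simple flop of arbitrary orbifolds, with any weights $(\vec a,\vec b)$. There is a descendant correspondence over $(B_o^+,B_o^-)$ which preserves Novikov variables.
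\end{thm}

For the flops of Theorem \ref{ccl} we have $S_o^\pm=\emptyset$. The degenerate case $(p,q)=(1,0)$ contracts a divisor, and falls under Theorem \ref{mainA}.

\subsection{Future direction}
When $S_o^\pm\neq\emptyset$, we prove invariance with the coordinates of the $\one^\pm_\kappa$ kept as variables. We also prove it along the hypergeometric mirror map (Theorem \ref{allg}). We do not prove that these coordinates can be set to zero. Unlike \cite{CCL}, we give no closed formula for $\F$. Non-toric flops over a base of positive dimension are not treated.

\section{Preliminary}
\subsection{Crepant wall-crossings}
We follow \cite{CIJ}. Let $\LL\subset\Z^m$ be a lattice, so that $\LL\otimes\C^*$ acts on $\C^m$. Let $\X^\pm$ be projective quotients for adjacent chambers $C_\pm\subset\LL_\R^\vee$. Let $e=(l_1,\dots,l_m)$ be the primitive vector of $\LL$ which is normal to the wall and positive on $C_+$. We assume crepancy, $\sum l_i=0$, and put $r=\sum_{l_i>0}l_i$. This is a {\it toric flop} if at least two $l_i$ are positive and at least two are negative; the nonzero $l_i$ then form $(\vec a,-\vec b)$. Otherwise it is a divisorial contraction or its inverse.

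Put $H^\pm=H(\X^\pm)$. The toric divisors form a vector $u=(u_i)\in\LL\otimes H^2(\X^\pm)$. For $f\in\LL_\Q/\LL$, let $\one_f$ be the class of the fixed locus of $e^{-2\pi\ii f}$, or zero if this is empty. Its degree is $\iota(f)=\sum\fr{-f_i}$. Fix $M$ with $Mf=0$ whenever $\one_f\ne0$. Choose a splitting $\LL=\LL'\oplus\Z e$ and write
\[u=u'+ve,\qquad y^{d'+\kappa e}=y'^{d'}w^\kappa .\]
Then $c_1(\X^\pm)=\sum u_i'$. For $p\in\LL^\vee$ put
\[
\Psi_\pm(\O(p))=\sum_f\widehat\Gamma_f\,e^{2\pi\ii p\cdot(f+u)}\one_f,\qquad\widehat\Gamma_f=\prod_i\Gamma(1-\fr{-f_i}+u_i).
\]
We use two known facts.
\begin{enumerate}
\item[(K1)] $\Psi_\pm:K(\X^\pm)_\C\to H^\pm$ is an isomorphism \cite{BH1}. It takes the Euler pairing $\chi(E_2,E_1)$ to $(2\pi)^{-\dim\X}(e^{\pi\ii c_1}\Psi E_1,e^{\pi\ii\mu}\Psi E_2)$, where $\mu=\deg-\frac12\dim\X$ \cite{Iri}.
\item[(K2)] There is an isomorphism $K(\X^+)\to K(\X^-)$ which preserves $\chi$ and sends $\O(p)$ to $\O(p)$ for $0\le p\cdot e<r$ \cite{HL,CIJS}.
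\end{enumerate}

\subsection{Mirror theorem}
Let $\mathsf S(\tau,z)\alpha=\alpha+\sum_\mu\cor{\alpha,T_\mu/(z-\psi)}_0T^\mu$, for dual bases $T_\mu,T^\mu$. It satisfies $z\partial_\alpha\mathsf S=\mathsf S\circ(\alpha\star_\tau)$ and $\mathsf S1=1+\tau/z+O(z^{-2})$. For $k\in\N^m$, where $0\in\N$, and a finite set $S\subset\N^m$, put
\begin{gather*}
(D)_a=\frac{\prod_{b\le0,\ \fr b=\fr a}(D+bz)}{\prod_{b\le a,\ \fr b=\fr a}(D+bz)},\qquad
I_k^\pm=\sum_{d\in\LL_\Q}y^{d+u/z}\prod_i(u_i)_{d_i-k_i}\one_d,\\
I^\pm=\sum_{\mathbf n\in\N^S}\frac{x^{\mathbf n}}{\mathbf n!\,z^{|\mathbf n|}}I^\pm_{\sum n_ss}.
\end{gather*}
Let $\rho^\pm(s)\in\Q^m_{\ge0}$ be the vector which is congruent to $s$ modulo $\LL_\Q$ and is supported on a cone of the fan of $\X^\pm$. Put $x_s^\pm=x_sy^{s-\rho^\pm(s)}$. Then $y^{-u/z}I^\pm$ is a power series in the $x_s^\pm$ and the $y^d$, $d\in C^\vee_\pm\cap\frac1M\LL$. The only relations within a cone of the common coarsening of the two fans are multiples of $e$. So $x_s^+/x_s^-$ is a power of $w$.

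The series $I^\pm$ is the $S$-extended $I$-function. By \cite{CCIT} and the ruling of Givental's cone \cite{Tse},
\begin{equation}\label{mirror}
I^\pm=\mathsf S^\pm(\tau^\pm,z)\,\Upsilon^\pm .
\end{equation}
Here $\tau^\pm-u\log y$ and $\Upsilon^\pm-1$ are power series vanishing at the origin, with coefficients in $H^\pm$ and $H^\pm[z]$ respectively. They are unique. Hence they are homogeneous for $\deg z=1$, $\deg y^d=\sum d_i$, $\deg x_s=1-\sum s_i$. Note that $\deg w=0$.

At the origin, $y^{-u/z}z\partial_{x_s^+}I^+$ equals $\prod(u_i)_{-\rho_i}\one_{s-\rho}$, where $\rho=\rho^+(s)$. This is a polynomial in $z$ with constant term $\prod u_i^{\lfloor\rho_i\rfloor}\one_{s-\rho}$. Since $\X^+$ is complete, $\LL$ contains a strictly positive vector, so $\N^m$ surjects onto $\Z^m/\LL$. The constant terms therefore span $H^+$ \cite{BCS}. {\it We fix $S$ so that they form a basis.}

\subsection{Hodge theory}
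An element of a mixed Hodge structure has {\it type $p$} if it lies in $\bigoplus_qI^{p,q}$, for Deligne's splitting $I^{p,q}$. This grading splits the Hodge filtration $\Fil$. It is compatible with morphisms, duals and tensor products. A {\it variation} means an admissible graded-polarizable variation of mixed $\Q$-Hodge structure, or a summand of its complexification cut out by a $\C$-linear combination of Hodge endomorphisms.
\begin{enumerate}
\item[(H1)] A variation on a curve has quasi-unipotent local monodromy, and a limit mixed Hodge structure at each puncture. After a finite cover, $\Fil$ extends to a filtration of the canonical extension by subbundles. The monodromy invariants form a constant subvariation, and the monodromy on $\mathrm{gr}^W$ is semisimple \cite{SZ,Del}.
\item[(H2)] Mixed Hodge modules are stable under the six operations, and are variations where they are smooth. The group $H^1$ of a punctured disc is the space of monodromy coinvariants of the limit, twisted by $(-1)$. On a curve, $\Fil$ on cohomology is computed by the filtered logarithmic de Rham complex. Here the residues have eigenvalues in $[0,1)$ where one extends by $Rj_*$, and in $(0,1]$ where one extends by $j_!$ \cite{Sai}.
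\end{enumerate}

\section{Hypergeometric monodromy and its two gradings}
\subsection{The monodromy representation}
For $c\in\C^m$ define two monic polynomials of degree $r$:
\[
P_\pm(\zeta;c)=\prod_{\pm l_i>0}\big(\zeta^{|l_i|}-e^{\mp2\pi\ii c_i}\big).
\]
Regard $u'$ as a coordinate on $\LL'_\C$, and let $\Lambda=\C[u']/(u')^{\dim\X+1}$. Put
\[V=\bigoplus_{f'\in\frac1M\LL'/\LL'}V_{f'},\qquad V_{f'}=\{h\in\Lambda[\zeta]:\deg_\zeta h<r\}.\]
Let $T_\pm$ act on $V_{f'}$ as multiplication by $\zeta$ modulo $P_\pm(\zeta;f'+u')$. This is Levelt's representation \cite{BeH}, taken over $\Lambda$. Let $G\subset GL(V)$ be the Zariski closure of $\langle T_+,T_-\rangle$, and $G^0$ its identity component.

Write $f=f'+\alpha e$ with $\alpha\in\Q/\Z$, and $u_i=u_i'+l_iv$. The Chinese remainder theorem gives isomorphisms
\begin{equation}\label{crt}
V\xrightarrow{\ \sim\ }\bigoplus_f\Lambda[v]\Big/\Big(\prod_{\pm l_i>0,\ f_i\in\Z}u_i\Big),\qquad h\mapsto\big(\widehat\Gamma_f\,h_{f'}(e^{2\pi\ii(\alpha+v)})\big)_f .
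\end{equation}
Grade the $f$-th summand by $\iota(f)$ plus the polynomial degree. This defines two gradings $\deg_\pm$ on $V$. Let $N_\pm$ be multiplication by $v$ under \eqref{crt}. The unipotent part of $T_\pm$ is $e^{2\pi\ii N_\pm}$, so $e^{bN_\pm}\in G^0$ for all $b\in\C$.

The coordinates with $\pm l_i>0$ have no common zero on $\X^\pm$. Hence \eqref{crt} induces graded surjections $\Psi_\pm:(V,\deg_\pm)\to H^\pm$. The elements $(e^{2\pi\ii p\cdot(f'+u')}\zeta^{p\cdot e})_{f'}$ with $0\le p\cdot e<r$ span $V$, and they map to $\Psi_\pm(\O(p))$. By (K1) and (K2), the maps $\Psi_+$ and $\Psi_-$ have the same kernel and induce the same Euler pairing on $V$. The operator $T_\pm$ descends to tensoring by a line bundle on $\X^\pm$. So {\it $G$ preserves this kernel and this pairing}.

Let $\Phi(s)=w^s/\prod_i\Gamma(1+c_i+l_is)$ and $w_*=\prod_{l_i\neq0}l_i^{l_i}$. Define polynomials $h_\pm(c,w)$ in $\zeta$, of degree $<r$, by
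\[
h_\pm(c,w)(e^{2\pi\ii s})\equiv\sum_{j\in\Z}\Phi(s+j)\pmod{P_\pm(e^{2\pi\ii s};c)}.
\]
The terms with $\pm j\ll0$ vanish modulo $P_\pm$. The others form a series which converges for $|w/w_*|^{\pm1}<1$, and $h_\pm$ is holomorphic in $c$. The next lemma is the usual Mellin--Barnes computation; compare \cite{BH2,CIJ}.

\begin{lm}\label{barnes}
The function $h_+$ continues along all paths in $\C^*\setminus\{w_*\}$, holomorphically in $c$. Its continuation along $\arg w=(r-1)\pi$ is $h_-$.
\end{lm}
\begin{proof}
The ratio $\Phi(s+1)/\Phi(s)$ is rational in $s$. It gives a hypergeometric equation for $h_\pm$ which is polynomial in $c$ and singular only at $0,w_*,\infty$. This proves the first claim, and reduces the second to generic $c$. Let $\zeta_0$ be a root of $P_+$, and consider
\[
\int_{-\ii\infty}^{\ii\infty}\Phi(s)\,\frac{P_-(\zeta_0)}{P_-(e^{2\pi\ii s})}\,\frac{e^{2\pi\ii s}}{e^{2\pi\ii s}-\zeta_0}\,ds .
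\]
The contour has the poles over $\zeta_0$ on its right, and those over the roots of $P_-$ on its left. By Stirling's formula the integral converges for $(r-2)\pi<\arg w<r\pi$. For small $|w|$, closing the contour to the right gives $-h_+(\zeta_0)$. For large $|w|$, closing it to the left gives
\[\sum_{P_-(\zeta_1)=0}\frac{h_-(\zeta_1)P_-(\zeta_0)}{P_-'(\zeta_1)(\zeta_1-\zeta_0)}=-h_-(\zeta_0)\]
by Lagrange interpolation. So the two polynomials agree at $r$ points.
\end{proof}

Write $I_k^\pm=\sum_{d'}y'^{d'+u'/z}I^\pm_{d',k}(w,z)$. At $z=1$ we have $(u_i)_a=\Gamma(1-\fr{-a}+u_i)/\Gamma(1+a+u_i)$. Therefore
\begin{equation}\label{Ih}
I^\pm_{d',k}(w,1)=\Psi_\pm(h_{d',k}),\qquad h_{d',k}=h_\pm(d'-k+u',w)\in V_{d'} .
\end{equation}
By Lemma \ref{barnes}, $h_{d',k}$ is a single multivalued function. Its monodromies along small and large circles are $T_+$ and $T_-$.

\subsection{Conjugacy of limit gradings}
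The first paragraph of the next proof follows the normality argument of Deligne and Andr\'e \cite{And}.

\begin{lm}\label{conj}
Take a variation on $\P^1$ minus three points. Transport the limits at two punctures to one fibre $V$. Then the two gradings by type are conjugate under the identity component of the algebraic monodromy group $G$.
\end{lm}
\begin{proof}
We may assume that the variation is rational. Let $\mu_0,\mu_\infty:\C^*\to GL(V)$ define the two gradings. The local monodromies are quasi-unipotent and generate a dense subgroup of $G$, so every character of $G$ has finite order. By Chevalley's theorem, $G$ is the stabilizer of a line in a sum of tensor spaces of $V$. Passing to a tensor power $\mathbb T$, we see that $G$ is the pointwise stabilizer of $\mathbb T^G$. By (H1), both limits induce the same mixed Hodge structure on $\mathbb T^G$. So $\mu_0$ and $\mu_\infty$ preserve $\mathbb T^G$ and agree on it. Hence they normalize $G$, and $\mu_0(\lambda)^{-1}\mu_\infty(\lambda)\in G^0$ for all $\lambda$. Both are thus cocharacters of the connected group $G'=G^0\mu_0(\C^*)$.

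The image $\overline G'$ of $G'$ in $GL(\mathrm{gr}^WV)$ is reductive by (H1), and the kernel is unipotent. An irreducible representation of $\overline G'$ is the image of an equivariant idempotent $\vartheta$ on a tensor space of $\mathrm{gr}^WV$. Pass to a connected finite cover on which the monodromy lies in $G^0$ and the local monodromies are unipotent. There $\vartheta$ is a global flat section. It commutes with $\mu_0$, so it lies in $\Fil^0$ at one limit, and hence everywhere by (H1). It then induces an idempotent of constant rank on each bundle $\mathrm{gr}_\Fil^p$ over the compactified curve.

So $\mu_0$ and $\mu_\infty$ have the same weights in every irreducible representation of $\overline G'$. Characters separate semisimple conjugacy classes, so the two cocharacters are conjugate in $\overline G'$. They are then conjugate in $G'$, by the conjugacy of maximal tori in a connected solvable group. As $\mu_0(\C^*)$ centralizes $\mu_0$, they are conjugate under $G^0$.
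\end{proof}

\subsection{The Hodge structure on $V$}
We realize $V$ as a multiplicative convolution, as in \cite{Kat}, and study it by its Mellin transform, as in \cite{GL}.

\begin{prop}\label{hodge}
There is a variation on $\C^*\setminus\{(-1)^r\}$ with fibre $V_{f'}$, whose clockwise monodromies along small and large circles are $T_+$ and $T_-$. In the limits at $0$ and $\infty$ respectively, the elements of type $p$ form the subspace
\[\epsilon_{f'}\,e^{bN_\pm}\{h\in V_{f'}:\deg_\pm h=p_{f'}-p\}.\]
Here $\epsilon_{f'}\in\Lambda^\times$ and $p_{f'}\in\Q$ do not depend on the sign, and $b\in\C$ depends on neither the sign nor $f'$.
\end{prop}
\begin{proof}
Put $c=f'+u'$ and $\zeta=e^{2\pi\ii s}$. List the functions $\pm s+(c_i+j)/|l_i|$, for $\pm l_i>0$ and $0\le j<|l_i|$. Call them $\xi_1,\dots,\xi_r$ for the upper sign and $\eta_1,\dots,\eta_r$ for the lower sign. Up to units,
\[P_+=\prod_\nu(e^{2\pi\ii\xi_\nu}-1),\qquad P_-=\prod_\nu(e^{2\pi\ii\eta_\nu}-1).\]
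Let $j:(\C^*\setminus\{-1\})^r\to(\C^*)^r$ be the inclusion, and let $\varpi(x)=\prod x_\nu=t$. Let $\mathcal K$ be the local system of free $\Lambda$-modules spanned by
\[\prod_\nu x_\nu^{\xi_\nu}(1+x_\nu)^{-\xi_\nu-\eta_\nu}\Big|_{s=0}.\]
It is a character of finite order tensored with a truncated logarithm sheaf. So it is a variation on the bundle $\O\otimes\Lambda$, with $\Fil^{-k}$ given by the polynomials of degree $\le k$ in $u'$. Put $\mathcal M=R\varpi_*j_!\mathcal K[r]$. Let $\mathcal L$ be the local system spanned by $t^s$, over $\C[\zeta^{\pm1}]$ or a quotient of this ring. Let $R$ be the coefficient ring of $\mathcal M\otimes\mathcal L$.

\smallskip{\it Step 1: the Mellin transform.}
On $(\C^*)^r=(S^1)^r\times\R^r$, our sheaves are locally constant along the orbits of scaling in $\R^r$. So their cohomology on a fibrewise star-shaped open set is computed on the zero section. There they are extended by zero from the cube $\square=(-\pi,\pi)^r$, on which we trivialize them by principal branches. Thus
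\begin{equation}\label{mellin}
H^*(\C^*,\mathcal M\otimes\mathcal L)=H_c^{*+r}(\square,R)=R,\quad\text{in degree }0 .
\end{equation}
In the same way, the stalk of $\mathcal M$ at $t\in S^1$ is $R\Gamma_c(\square\cap\varpi^{-1}(t),\Lambda)[r]$. This slice is a disjoint union of open $(r-1)$-cells. There are $r$ of them if $t\ne(-1)^r$, and $r-1$ if $t=(-1)^r$.

\smallskip{\it Step 2: the local system.}
A perverse sheaf on $\C^*$ has cohomology in degrees $-1$ and $0$ only. Its Euler characteristic is the total dimension of its vanishing cycles. By \eqref{mellin}, every twist of ${}^p\mathcal H^i\mathcal M$ by a character has $H^0=0$ if $i\ne0$. Such a sheaf has no vanishing cycles, and its monodromy has no eigenvalue, so it is zero. Hence $\mathcal M$ is perverse, with Euler characteristic $\dim\Lambda$. By Step 1, the point $(-1)^r$ already contributes $\dim\Lambda$. So $\mathcal M[-1]$ is a variation $\mathbb V$ away from this point.

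\smallskip{\it Step 3: the monodromy.}
Take $R=\Lambda[\zeta^{\pm1}]$ and $t_0=(-1)^{r-1}$. Fix a branch of $\log t$ on the ray through $t_0$. The Gysin map of this ray is a map $\mathbb V_{t_0}\to H^0(\C^*,\mathcal M\otimes\mathcal L)=R$. Up to sign, it sends the $r$ cells to $r$ consecutive powers of $\zeta$. After rescaling \eqref{mellin} by a power of $\zeta$ independent of $f'$, it identifies $\mathbb V_{t_0}$ with $V_{f'}$.

Consider the restriction
\[\mathrm{res}_+:R\to H^1(\{0<|t|<1\},\mathbb V\otimes\mathcal L)=\mathbb V_{t_0}.\]
On the target, $\zeta$ acts by clockwise monodromy. The map is a left inverse of the Gysin map. The generator of $R$ is a cup product of $r$ classes, one from each factor $\C^*$. The $\nu$-th class, multiplied by $e^{2\pi\ii\xi_\nu}-1$, vanishes on $\{|x_\nu|<1\}$. These open sets cover $\varpi^{-1}\{|t|<1\}$, so $\mathrm{res}_+(P_+)=0$. Hence $\mathrm{res}_+$ is reduction modulo $P_+$, and the monodromy is $T_+$. Likewise the restriction $\mathrm{res}_-$ to $\{|t|>1\}$ is reduction modulo $P_-$, and the monodromy there is $T_-$.

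\smallskip{\it Step 4: a Hodge generator.}
Fix $f=f'+\alpha e$. Take $s=\alpha+v$ and $R=\Lambda[v]/(v^N)$ with $N$ large. Then $\mathcal L$ is a variation, and \eqref{mellin} is a mixed Hodge structure on which $u'$ and $v$ lower types by one.

Consider one factor $\C^*$ and drop the index $\nu$. Shifting $\xi$ and $\eta$ by integers does not change the variation. So we may assume that their constant terms are $-\beta$ and $-\beta'$, with $\beta,\beta'\in[0,1)$. Put $k=1+\lfloor\beta+\beta'\rfloor\in\{1,2\}$. The complex of (H2) is
\[
\O(-k[-1])\otimes R\xrightarrow{\ \nabla\ }\Omega^1(\log\{0,-1,\infty\})(-k[-1])\otimes R,\qquad\nabla=d+d\log\frac{(1+x)^{\xi+\eta}}{x^{\xi}}.
\]
The two line bundles have degrees $-k$ and $1-k$, so $\Fil^{3-k}H^1=0$. Hence any class in $\Fil^{2-k}$ has type $2-k$.

For $k=1$, take the class of $dx/x$. For $k=2$, take the class of $(1+\xi+\eta)\,dx/x+\nabla((1+x)\varrho)$, where $\varrho$ is a cut-off function equal to $1$ near $x=-1$. This form vanishes at $-1$, and it lies in $\Fil^0$ of the Dolbeault resolution. Cauchy's beta integral reads
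\[
\frac1{2\pi\ii}\int_{|x|=1}\frac{(1+x)^{\xi+\eta}}{x^\xi}\frac{dx}x=\frac{\Gamma(1+\xi+\eta)}{\Gamma(1+\xi)\Gamma(1+\eta)},\qquad\mathrm{Re}(\xi+\eta)>-1 .
\]
In this range the exact term in the second class has period zero. The period of that class is holomorphic for $\mathrm{Re}(\xi+\eta)>-2$. So in both cases the period is
\[2\pi\ii\,\frac{\Gamma(k+\xi+\eta)}{\Gamma(1+\xi)\Gamma(1+\eta)}.\]
The numerator is a unit of $\Lambda$. It is independent of $\alpha$, because $k+\xi+\eta$ has constant term $1-\fr{\beta+\beta'}$.

Now take the product over $\nu$. The numbers $\beta$ or $\beta'$ attached to an index $i$ are $(\fr{-f_i}+j)/|l_i|$, $0\le j<|l_i|$. By Gauss's multiplication formula, the corresponding factors in the denominator multiply to a constant times $|l_i|^{-u_i}\Gamma(1-\fr{-f_i}+u_i)$. Also, $\sum_\nu(2-k_\nu)+\iota(f)$ is independent of $\alpha$. So for some $\epsilon_{f'}$, $b$, $p_{f'}$ as in the statement, the element
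\begin{equation}\label{gen}
\epsilon_{f'}\,e^{bv}\,\widehat\Gamma_f^{-1}\in R^\times\quad\text{has type }\ p_{f'}+1-\iota(f).
\end{equation}
The factors of $\widehat\Gamma_f$ with $l_i=0$ are absorbed in $\epsilon_{f'}$, and the rescaling of Step 3 in $e^{bv}$.

\smallskip{\it Step 5: the limits.}
The section $t^{\alpha+v}$ spans a substructure of type $(0,0)$ in both limits of $\mathcal L$. By (H2), $\mathrm{res}_\pm$ is therefore a surjective morphism from $R$ to the $(-1)$-twist of the generalized $e^{2\pi\ii\alpha}$-eigenspace of $T_\pm$ in the limit of $\mathbb V$. Multiplying \eqref{gen} by homogeneous polynomials in $u',v$ gives all the types on this eigenspace. Comparison with \eqref{crt} finishes the proof.
\end{proof}

\begin{thm}\label{key}
Some $\sigma\in G^0$ carries the grading $\deg_+$ to the grading $\deg_-$.
\end{thm}
\begin{proof}
Apply Lemma \ref{conj} to the sum over $f'$ of the variations in Proposition \ref{hodge}. Let $\sigma'\in G^0$ be the conjugating element. It is $\Lambda$-linear and preserves each $V_{f'}$. Take $\sigma=e^{-bN_-}\sigma'e^{bN_+}$.
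\end{proof}

\section{Regularization map and quantum invariance}
\subsection{Correspondence}
Since $G$ preserves the common kernel of $\Psi_\pm$, we can define $\F:H^+\to H^-$ by $\F\Psi_+=\Psi_-\sigma$.

\begin{prop}\label{corr}
$\F$ is a graded isometry which commutes with multiplication by $u'$. For a flop, it commutes with restriction to the inertia stack of $\X^+\cap\X^-$.
\end{prop}
\begin{proof}
$\F$ is graded by Theorem \ref{key}. It is $\Lambda$-linear, so it commutes with $c_1$. It preserves the Euler pairing, and hence the Poincar\'e pairing by (K1).

On the quotient $\bigoplus_{f'}\Lambda[\zeta]/(P_+,P_-)$ of $V$, both $T_\pm$ act as $\zeta$. So $\sigma$ acts there as $e^{av}$ for some $a\in\C$. For a flop there is a further quotient $\C[v]/(v^2)$, given by $f=0$ and $u'=0$, on which the two gradings agree. Hence $a=0$. The restrictions of $\Psi_\pm$ to $\X^+\cap\X^-$ coincide and factor through the first quotient.
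\end{proof}

From now on we identify $H^+$ with $H^-$ by $\F$.

\subsection{Regularization map}
Let $\widehat F^\pm$ be the field of Puiseux series in $w^{\pm1}$, with $\log w$ adjoined. Let $F^\pm\subset\widehat F^\pm$ be the differential subfield generated over $\C$ by the rational powers of $w$ and the coordinates of all $I^\pm_{d',k}(w,1)$.

\begin{prop}\label{reg}
There is a differential isomorphism $\phi:F^+\to F^-$ which fixes the rational powers of $w$ and satisfies $\phi(I^+_{d',k})=I^-_{d',k}$ for all $d',k$.
\end{prop}
\begin{proof}
View both fields as fields of functions on the ray of Lemma \ref{barnes}. Take a polynomial relation among rational powers of $w$, coordinates of the $\Psi_+(h_{d',k})$ and their derivatives. A subgroup of finite index in the fundamental group fixes the powers of $w$ which occur. The Zariski closure of its monodromy contains $G^0$. So the relation survives when all $h_{d',k}$ are replaced by $\sigma^{\pm1}h_{d',k}$. By \eqref{Ih}, the substitution
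\[\Psi_+(h_{d',k})\longmapsto\Psi_+(\sigma^{-1}h_{d',k})=\F^{-1}I^-_{d',k}(w,1)\]
thus defines an isomorphism. The identity extends from $z=1$ to all $z$ because $\F$ is graded.
\end{proof}

Let $\mathsf M$ be the monoid of those $d'\in\frac1M\LL'$ which are nonnegative on the common facet of $C_\pm$. We regard all series as series in $y'^{d'}$ ($d'\in\mathsf M$), $\log y'$, $z$ and further formal variables, with coefficients in $\widehat F^\pm$. Two such series $A^\pm$ {\it match} if their coefficients lie in $F^\pm$ and $\phi(A^+)=A^-$ coefficientwise.

\begin{lm}\label{ext}
We have $y'^{u'/z}I^\pm_{0,0}=1+\tau_0^\pm/z+O(z^{-2})$, where $\tau_0^\pm$ has degree one. The series $\tau_0^\pm$ match, and $\F1=1$. For a flop, $\phi(\log w)=\log w$ and
\begin{equation}\label{tau0}
\tau_0^\pm=u\log y+\sum_{\kappa\in S_o^\pm}\tau^\pm_\kappa(w)\one^\pm_\kappa,\qquad0\ne\tau_\kappa^\pm\in w^{\pm\kappa}\C[\![w^{\pm1}]\!].
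\end{equation}
\end{lm}
\begin{proof}
Take the upper sign. The term $d=\kappa e$, $\kappa>0$, is a unit times $\prod u_i\cdot\one_d$, where the product runs over the $i$ with $l_i<0$ and $l_i\kappa\in\Z$. The degree of this class is a positive integer. Homogeneity gives the expansion, and Proposition \ref{reg} gives the matching. For a flop, this class is nonzero of degree one exactly when $\fr\kappa\in S_o^+$. Finally, restrict \eqref{tau0} to $H^2(\X^+\cap\X^-)=H^2(\X^\pm)$ and use Proposition \ref{corr} to get $\phi(\log w)=\log w$.
\end{proof}

\subsection{Genus zero}
Let $\varepsilon$ be a formal variable in $H^+=H^-$.

\begin{prop}\label{g0}
The operators $\mathsf S^\pm(\tau_0^\pm+\varepsilon,z)$ match. Hence so do the quantum products at $\tau_0^\pm+\varepsilon$.
\end{prop}
\begin{proof}
We work with power series in $y'$ and $x^+$. Let $\mathsf I^\pm$ be the square matrix with columns $y'^{-u'/z}z\partial_{x_s^+}I^\pm$, $s\in S$. These matrices match. By \eqref{mirror},
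\[
\mathsf I^\pm=\mathsf A^\pm\mathsf B^\pm,\qquad\mathsf A^\pm=y'^{-u'/z}\mathsf S^\pm(\tau^\pm,z),\qquad\mathsf B^\pm_s=z\partial_{x^+_s}\Upsilon^\pm+(\partial_{x^+_s}\tau^\pm)\star\Upsilon^\pm .
\]
Since $\deg w=0$, the coefficients of $\mathsf A^\pm=\mathrm{id}+O(z^{-1})$ and of its inverse lie in $\widehat F^\pm[z^{-1}]$. Those of $\mathsf B^\pm$ lie in $\widehat F^\pm[z]$. By the choice of $S$, the matrix $\mathsf B^+$ is unitriangular at $y=x^+=0$. So it is invertible, and by homogeneity its inverse also has coefficients in $\widehat F^+[z]$.

Thus $\mathsf A^+\mathsf B^+$ is the Birkhoff factorization of $\mathsf I^+$. By uniqueness, it is fixed by all automorphisms over $F^+$ of an algebraic closure of $\widehat F^+$. So its factors have coefficients in $F^+$. In the identity
\[(\mathsf A^-)^{-1}\phi(\mathsf A^+)=\mathsf B^-\phi(\mathsf B^+)^{-1},\]
the left side is $\mathrm{id}+O(z^{-1})$ and the right side has no negative powers of $z$. Hence $\mathsf A^\pm$ match. Applying them to $1$ shows that $\tau^\pm$ match.

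By uniqueness in \eqref{mirror}, $\tau^\pm-\tau_0^\pm$ vanishes at $y'=x^+=0$. Also, $\partial\tau^+/\partial x^+$ equals $\mathsf B^+|_{z=0}$ at $y=x^+=0$, so it is invertible. Therefore $\varepsilon=\tau^+-\tau_0^+$ is an invertible change of variables over $F^+$. Its image under $\phi$ is $\varepsilon=\tau^--\tau_0^-$, and the claim follows.
\end{proof}

\section{Higher-genus invariance}
\subsection{Semisimplicity}
The following fact is well known; we include a short proof.

\begin{lm}\label{ss}
The big quantum cohomology of $\X^\pm$ is generically semisimple.
\end{lm}
\begin{proof}
By symmetry, take the upper sign. Define $\theta_i$ by $\theta_iy^d=d_iy^d$. At $x=0$ we have
\[I_k=\prod_i\prod_{a=0}^{k_i-1}(z\theta_i-az)I_0,\qquad I_{k+d}=y^dI_k\ \ (d\in\LL),\qquad z\partial_{x_s}I=I_s .\]
Put $U_i=\theta_i\tau^+$. Substitute \eqref{mirror} and let $z\to0$. In the quantum ring at $\tau^+|_{x=0}$ we get $U^{k+d}=y^dU^k$ and $\partial_{x_s}\tau^+=U^s$. So the $U_i$ generate this ring over the fraction field of the series in $y$. They are invertible, as $\LL$ contains a strictly positive vector. The ring is therefore a quotient of the coordinate ring of the generic fibre of
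\[\{U\in\LL_\C:\textstyle\prod U_i\ne0\}\to\mathrm{Hom}(\LL,\C^*),\qquad U\mapsto(d\mapsto U^d).\]
These are smooth varieties of equal dimension, so that fibre is finite and reduced.
\end{proof}

We use Teleman's theorem \cite{Tel} in the following form. Suppose that quantum cohomology is generically semisimple, and work over the algebraic closure of the fraction field of the series in $Q,\tau'$. Let $\mathcal E=c_1+\sum(1-\deg T_\mu)\tau^\mu T_\mu$ be the Euler field. The eigenvalues of $\mathcal E\star$ are canonical coordinates, and so are distinct. The operators $\mathcal E\star$ and $\mu$ determine a unique $R$-matrix by a linear recursion. The Gromov--Witten classes $\Omega^\tau_{g,n}$ on $\overline{\mathcal M}_{g,n}$ are obtained by letting $R$ act on the topological field theory of $\star_\tau$. In particular, this construction commutes with isomorphisms of fields.

\subsection{Main result}
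Let $B$ be a subspace which contains $H^2(\X^\pm)$ and the values of $\tau_0^\pm$. We note that
\begin{equation}\label{inj}
\text{the substitution }\tau=\tau_0^\pm+\varepsilon,\ \varepsilon\in B,\text{ is injective on series in }(t,Q,\tau')\text{ on }B.
\end{equation}
Indeed, $\tau_0^\pm-u\log y$ vanishes at $y=0$. Up to an invertible shift of $\varepsilon$, the substitution is thus $\tau=u\log y+\varepsilon$.

\begin{thm}\label{allg}
For every crepant wall-crossing, all correlators of $\X^\pm$ at $\tau_0^\pm+\varepsilon$ match. So do the classes $\Omega_{g,n}$.
\end{thm}
\begin{proof}
The products match by Proposition \ref{g0}. The pairings and the operators $\mu$ agree. The Euler fields agree, since $\F c_1=c_1$ and $\tau_0^\pm$ has degree one.

Let $\mathbb K^\pm$ be the fraction field of $F^\pm[\![\mathsf M,\varepsilon]\!]$. By Lemma \ref{ss}, \eqref{inj} and Teleman's theorem, the coordinates of $\Omega^\pm_{g,n}$ are algebraic over $\mathbb K^\pm$. Every extension of $\phi$ to algebraic closures takes $\Omega^+_{g,n}$ to $\Omega^-_{g,n}$. So these coordinates lie in $\mathbb K^\pm$. They also lie in $\widehat F^\pm[\![\mathsf M,\varepsilon]\!]$. Clear denominators and apply an $F^\pm$-linear retraction $\widehat F^\pm\to F^\pm$ coefficientwise. This shows that they lie in $F^\pm[\![\mathsf M,\varepsilon]\!]$, so they match.

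For $2g-2+n>0$, the descendant correlators are universal polynomials in the ancestor correlators and the coefficients of $\mathsf S$ \cite{KM}. The correlators with $(g,n)=(0,2)$ are quadratic in $\mathsf S$. Those with $(g,n)=(0,1)$ and $(0,0)$ follow by the string and dilaton equations.
\end{proof}

\begin{thm}\label{wall}
Every crepant wall-crossing has a descendant correspondence over $H^2_\orb(\X^\pm)$. A toric flop also has one over $B_o^\pm$, and in this case both preserve Novikov variables.
\end{thm}
\begin{proof}
$\F$ preserves $H^2_\orb$. By \eqref{tau0}, $B_o^\pm$ is spanned by the coefficients of $\tau_0^\pm$ with respect to linearly independent functions. So $\F B_o^+=B_o^-$ by Lemma \ref{ext}. In either case, restrict Theorem \ref{allg} to $\varepsilon\in B^\pm$. By \eqref{inj}, $\phi$ induces an isomorphism between the rings generated by the correlators on $B^\pm$, and hence between their fraction fields.

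For a flop, the substitution sends $Q^d$ to $y^de^{\varepsilon\cdot d}$. Here $\phi$ fixes $y^d$, and $\F\varepsilon\cdot d=\varepsilon\cdot d$ by Proposition \ref{corr}.
\end{proof}

\begin{thm}\label{Keq}
A toric $K$-equivalence of projective toric orbifolds with trivial generic stabilizers has a descendant correspondence over $H^2_\orb(\X^\pm)$. If it is an isomorphism in codimension one, it has one which preserves Novikov variables.
\end{thm}
\begin{proof}
Each stacky fan carries the piecewise linear function equal to $1$ on its ray generators. $K$-equivalence means that these two functions coincide. Subdivide each fan successively at the missing generators of the other. Each star subdivision is a crepant wall-crossing. The resulting orbifolds are $K$-equivalent and isomorphic in codimension one.

Kawamata proved that a toric $K$-equivalence of projective $\Q$-factorial toric pairs, which is an isomorphism in codimension one, is a composition of toric flops \cite[Theorem 5]{Kaw}. Apply this to the coarse spaces with their standard boundaries. Each flop is a crepant wall-crossing of the associated orbifolds. The field $L(\X,H^2_\orb)$ depends only on $\X$, so the correspondences of Theorem \ref{wall} can be composed. In the last assertion no subdivision is needed.
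\end{proof}

\section{Simple flops of arbitrary orbifolds}
We reduce to the local model by degeneration, following the strategy of \cite{LLW,ILLW}. We use the degeneration formula of \cite{AF}. It applies when an orbifold degenerates, with smooth total space, to two components meeting transversally along a smooth divisor $E$. Its descendant invariants are then sums over connected bipartite graphs. Each graph contributes a positive weight times a product of relative invariants, one for each vertex. Each edge carries a contact order in $\Q_{>0}$ and a pair of dual classes in $H(E)$.

\subsection{Relative invariants of the local model}
Let $E=\P(\vec a)\times\P(\vec b)\subset\mathcal P^+\cap\mathcal P^-$ be the divisor at infinity. Its class is $\xi$, and its normal bundle $\mathcal N=\O(1,1)$ is ample. Take $v=h$ and $u'=\xi$, and set $\log y'=0$ in $\tau_0^\pm$. By Proposition \ref{corr}, $\F$ commutes with restriction to $E$. By adjunction it commutes with the push-forward $i_*$ from $E$. Moreover $\tau_0^\pm|_E=v\log w$.

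Fix a homogeneous basis of $H(E)$ which contains $1$ and respects the sectors. A relative condition is a list $\lambda=\{(m_j,\delta_j)\}$ of contact orders and basis elements. Put $|\lambda|=\sum m_j$, and call the part $(1,1)$ {\it trivial}. The triangularity argument below is a variant of those in \cite{MP,CDH}.

\begin{lm}\label{rel}
The connected descendant correlators of $(\mathcal P^\pm,E)$ at $\tau_0^\pm$, with genus $g$, with $n$ insertions and with relative condition $\lambda$, match whenever $(g,n,\lambda)\ne(1,0,\emptyset)$.
\end{lm}
\begin{proof}
We use lexicographic induction on
\[\big(|\lambda|,\ g,\ n,\ \text{the number of nontrivial parts},\ \text{the sum of their contact orders}\big).\]
Take the absolute correlator of genus $g$ and $\xi$-degree $|\lambda|$ with the given $n$ insertions. Add an insertion $(i_*\delta_j)\psi^{\lceil m_j\rceil-1}$ for each nontrivial part. These correlators match by Theorem \ref{allg}; if $g=1$ and there is no insertion, insert $\xi$ and use the divisor equation.

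Degenerate $\mathcal P^\pm$ to $\mathcal P^\pm\cup_E\mathcal T$, where $\mathcal T=\P_E(\mathcal N\oplus\O)$. Let the added insertions specialize to the zero section of $\mathcal T$. The $\mathcal T$-vertices contribute polynomials in $\log w$ and rational powers of $w$, which are the same for both signs. By induction we may discard each graph whose $\mathcal P$-vertices are all of lower order. Since $\mathcal N$ is ample, a remaining graph has a single $\mathcal P$-vertex, with the given $|\lambda|,g,n$. Each of its $\mathcal T$-vertices has genus zero, a fibre class, and one edge. Let $m$ be the contact order of that edge.

Suppose that such a vertex has no insertion. Its moduli space has virtual dimension $m-1$ over $E$, and the integrand is pulled back from $E$. So it contributes only to a trivial part, with a nonzero factor. Hence, up to lower order, the added insertions lie on distinct vertices.

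Consider the vertex with the insertion for $(m_j,\delta_j)$. Then $m\equiv m_j$ modulo $1$. The moduli space has virtual dimension $\lfloor m\rfloor$ over a sector of $E$, and the integrand has degree at most $\lfloor m_j\rfloor$ along the fibres. So $m\le m_j$. If $m=m_j$, the contribution is $c\,(\delta_j,\cdot)$, where $c$ is an integral over the fibre.

We check that $c\ne0$. A marking over $0$ cannot lie on a contracted subcurve. Such a subcurve would have two branches of positive degree, and each would contain a relative marking. So we may successively impose the vanishing of the Taylor coefficients of the map at the marking, of orders $0\le a<m$ with $a\equiv m$ modulo $1$. These conditions have class $\mathrm{ev}^*[0]$ for $a=0$, and $a\psi$ for $a>0$. They cut out the single unobstructed map $x\mapsto x^m$. Hence $c>0$.

Thus the absolute correlator is a nonzero multiple of the desired one plus matching terms, and the multiple is the same for both signs.
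\end{proof}

\subsection{The global correspondence}
\begin{thm}\label{global}
Every simple flop with weights $(\vec a,\vec b)$ has a descendant correspondence over $(B_o^+,B_o^-)$ which preserves Novikov variables.
\end{thm}
\begin{proof}
Let $\mathcal Y$ be the common weighted blow-up, with exceptional divisor $E$. Blow up $\X^\pm\times\C$ along $Z^\pm\times0$, with weights $(\vec b,1)$ and $(\vec a,1)$ respectively. This degenerates $\X^\pm$ to $\mathcal Y\cup_E\mathcal P^\pm$.

Let $\mathsf H^\pm$ be the space of pairs $(\alpha_{\mathcal Y},\alpha_{\mathcal P})\in H(\mathcal Y)\oplus H(\mathcal P^\pm)$ which agree on $E$ and vanish on the sectors contained in $E$. As $H(E)$ has no odd classes, Mayer--Vietoris identifies $\mathsf H^\pm$ with the cohomology of those sectors of the total space which dominate $\C$. Restriction to a general fibre is a graded surjection $\mathsf H^\pm\to H(\X^\pm)$. It pulls back the Poincar\'e pairing to the sum of the pairings of $\mathcal Y$ and $\mathcal P^\pm$. So its kernel is the radical of that sum. The map $(\alpha_{\mathcal Y},\alpha_{\mathcal P})\mapsto(\alpha_{\mathcal Y},\F\alpha_{\mathcal P})$ therefore descends to a graded isometry $\F:H(\X^+)\to H(\X^-)$. It fixes $1$ and commutes with restriction to the complement of $Z^\pm$.

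Choose a divisor class $D$ with $D|_{Z^+}=h$, and write $t=t'+D\log w$ with $t'|_{Z^+}=0$. Put $\tau_0^\pm=t+\sum_\kappa\tau_\kappa^\pm(w)\one^\pm_\kappa$. This class lifts to a pair whose $\mathcal P$-component is the local $\tau_0^\pm$. For both signs, its $\mathcal Y$-component is the pull-back of $t$ from $\X^+$. So the classes $\tau_0^\pm$ match.

Expand the correlators at $\tau_0^\pm$ in $t'$ and the $e^{t'\cdot d}$, and apply the degeneration formula. Let $\omega$ be ample on $X_0$. Then $\omega-\delta E$ is ample on $\mathcal Y$ for small $\delta>0$, and the curve classes of the $\mathcal Y$-vertices meet $E$ nonnegatively. So each coefficient is a finite sum over graphs. The $\mathcal Y$-vertices contribute polynomials in $\log w$ and rational powers of $w$, which are the same for both signs. The $\mathcal P$-vertices match by Lemma \ref{rel}.

Hence all correlators at $\tau_0^\pm$ match. By Taylor expansion, so do those at $\tau_0^\pm+\varepsilon$. The proof of Theorem \ref{wall} now applies.
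\end{proof}

\end{document}
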